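# Asymptotic stability of degenerate stratifications for the confined IPM equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and asymptotic stability for the incompressible porous media equation in a slab of any dimension, near decreasing density profiles whose derivative may vanish. Every nonconstant nonincreasing real-analytic profile is covered. The perturbations are small displacements of the density layers. For zeros of finite order, this answers a question of Castro, Córdoba and Lear. We also show that our decay rates for smooth data are optimal, that high Sobolev norms can grow, and that stability fails for unrestricted perturbations.

## 1. Introduction and results

Let $d\ge1$, $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\Omega=\mathbb T^d\times(-1,1)$, with points $(x,y)$ and vertical unit vector $\mathbf e$. The confined incompressible porous media (IPM) equation is
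$$
\partial_t\rho+u\cdot\nabla\rho=0,\qquad u=-\nabla p-\rho\,\mathbf e,\qquad \operatorname{div}u=0,\qquad u\cdot\mathbf e|_{\partial\Omega}=0. \tag{1.1}
$$
Thus $u=-\mathbb P(\rho\mathbf e)$, where $\mathbb P$ is the $L^2$ projection onto the orthogonal complement of $\{\nabla p:p\in H^1(\Omega)\}$. Every profile $\rho=\Theta(y)$ is a steady state.

### Known results

The following results concern two space dimensions, that is, $d=1$.

- Elgindi [E] proved asymptotic stability of $\Theta=-y$ on $\mathbb R^2$ and $\mathbb T^2$.
- Castro, Córdoba and Lear [CCL] proved it in the channel $\Omega$. Their perturbations lie in $H^m$, $m\ge10$, and their normal derivatives of even order vanish on $\partial\Omega$. Jo and Kim [JK] and Park [P] lowered the regularity to $m\ge4$ and $m\ge3$, respectively.
- The strongest result we know in the channel is due to Banihashemi, Mohammadkhani and Nguyen [BMN]. Smooth profiles with $\sup\Theta'<0$ are stable in $H^m$ for integers $m\ge3$, under boundary compatibility conditions on the profile and the perturbation. Smooth profiles with $\sup\Theta'>0$ are unstable.
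- Without boundaries, stability holds in $H^s$ for every $s>2$. See [BJPW] for uniformly decreasing profiles on $\mathbb T\times\mathbb R$, and [BCSW, LL] for linear profiles on $\mathbb R^2$. The paper [BCSW] also reaches a critical Besov space.

All these stability theorems require $\sup\Theta'<0$. In [CCL], the extension to profiles with $\Theta'=0$ at some height is posed as "a highly non trivial problem". The borderline case $\sup\Theta'=0$ is also left open in [BMN]. This is the case we treat.

### Main theorem

Let $\Theta$ be Lipschitz and nonincreasing. Put $\mu=-\Theta'$ and $\mu(I)=\int_I\mu$. We assume that there are $K\ge1$ and $\alpha\ge0$ such that, for every interval $I\subset[-1,1]$,
$$
\|\mu\|_{L^\infty(I)}\le K\frac{\mu(I)}{|I|},\qquad K^{-1}|I|^{1+\alpha}\le\mu(I)\le K|I|. \tag{H}
$$

Condition (H) holds if $\mu$ is comparable to $\prod_{j=1}^n|y-y_j|^{\alpha_j}$, with distinct $y_j\in[-1,1]$, $\alpha_j\ge0$ and $\alpha=\max\alpha_j$. Indeed, on at least half of $I$ we have $|y-y_j|\ge|I|/(4n)$ for all $j$. On that set, $\mu\gtrsim\|\mu\|_{L^\infty(I)}$ and $\mu\gtrsim|I|^\alpha$. So (H) covers:

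- every smooth nonincreasing $\Theta$ whose derivative has only zeros of finite order, and in particular every nonconstant nonincreasing $\Theta$ that is real-analytic on $[-1,1]$;
- every decreasing bi-Lipschitz $\Theta$, with $\alpha=0$.

Fix $\delta\in(0,1]$. For $\delta=1$, the space $C^\delta$ means Lipschitz. Set
$$
\beta=\frac{\delta}{2+\alpha}\le\frac12,\qquad\text{and fix an integer}\quad N>d+4+\frac3{2\beta}.
$$
For $h=h(x,z)$ on $\Omega$, with $\nabla=(\nabla_x,\partial_z)$, define
$$
\|h\|_{\mathcal D}=\|\nabla h\|_{L^2_zH^{N-1}_x}+\|\nabla h\|_{L^\infty_zH^{N-2}_x}+\|\nabla h\|_{C^\delta_zH^{N-3}_x}.
$$
Note that $\|h\|_{\mathcal D}\lesssim\|h\|_{H^N(\Omega)}$. We write $\langle t\rangle=1+|t|$.

**Theorem 1.** *Assume (H). There are $\varepsilon_0,C>0$, depending only on $d,K,\alpha,\delta,N$, with the following property. Let $h_0=0$ on $\partial\Omega$ and $\|h_0\|_{\mathcal D}\le\varepsilon\le\varepsilon_0$. Define $\rho_0$ by*
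$$
\rho_0(x,z+h_0(x,z))=\Theta(z), \tag{1.2}
$$
*and let $\Theta^*(y)$ be the decreasing rearrangement of $\rho_0$. Then $\|\Theta^*-\Theta\|_\infty\le C\varepsilon$, and (1.1) has a unique global Lipschitz solution with datum $\rho_0$. It satisfies $\|\nabla\rho(t)\|_\infty+\|\nabla u(t)\|_\infty\le C$ and*
$$
\|\rho(t)-\Theta^*\|_\infty\le C\varepsilon\langle t\rangle^{-\frac{1+\delta}2},\qquad \|u(t)\|_\infty\le C\varepsilon\langle t\rangle^{-1-\beta}. \tag{1.3}
$$
*Moreover $\rho(t,x,z+h(t,x,z))=\Theta^*(z)$, where*
$$
\|\nabla h(t)\|_{C^\delta}\le C\varepsilon,\qquad \|\nabla h(t)\|_\infty\le C\varepsilon\langle t\rangle^{-\beta},\qquad\|h(t)\|_\infty\le C\varepsilon\langle t\rangle^{-\frac{1+\delta}{2+\alpha}}. \tag{1.4}
$$
*If $\Theta\in C^1$, then $\rho(t)\to\Theta^*$ in $C^1$. If $\rho_0\in H^m$ for an integer $m>(d+3)/2$, then $\rho(t)\in H^m$ for all $t$.*

By the inverse function theorem, (1.2) includes every $\rho_0=\Theta(y+\xi(x,y))$ with $\xi|_{\partial\Omega}=0$ and $\|\xi\|_{H^N}$ small. For example, for $\Theta=-y^3$ and $\delta=1$ we can take $N=12$ in two dimensions and $N=13$ in three. The rates in (1.3) are then $t^{-1}$ and $t^{-5/4}$.

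The theorem also gives new information when $\sup\Theta'<0$. The profile need only be Lipschitz, and $h_0$ needs only $C^{1,\delta}$ regularity in the vertical variable. For smooth $\Theta$, *every* small $H^N$ perturbation vanishing on $\partial\Omega$ has the form (1.2), with no further compatibility condition. For $\Theta=-y$ and $d=1$ we can take $N=9$, so our class of data contains that of [CCL].

The next two results show that a degenerate profile requires a statement of this form.

**Theorem 2 (optimal rates and norm growth).** *Assume (H) with $\alpha>0$, and that $\mu(z)\asymp|z-z_0|^\alpha$ near some $z_0\in(-1,1)$. Let $\varphi\in C_c^\infty(-1,1)$ equal $(z-z_0)^2$ near $z_0$. Take $h_0=\varepsilon\varphi(z)\cos x_1$ with $\varepsilon>0$ small. Then $\Theta^*=\Theta$ and, for large $t$,*
$$
\|h(t)\|_\infty\asymp\varepsilon t^{-\frac2{2+\alpha}},\qquad\|\nabla h(t)\|_\infty\asymp\varepsilon t^{-\frac1{2+\alpha}},\qquad\|\rho(t)-\Theta\|_\infty\asymp\varepsilon t^{-1}.
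$$
*Also $\limsup_{t\to\infty}t^{1+\frac1{2+\alpha}}\|u(t)\|_\infty>0$. For every integer $m\ge1$ and large $t$,*
$$
\|\rho(t)-\Theta\|_{C^m}\gtrsim\varepsilon\,t^{\frac m{2+\alpha}-1}.
$$

For $\Theta=-y^3$ and $d=1$, this solution is smooth for all time, but its $H^7$ norm grows at least like $t^{1/4}$. So the uniform $H^{10}$ bound of [CCL] is false for this profile.

**Proposition 3 (unrestricted perturbations).** *Let $\Theta\in C^1$ be nonincreasing, with $\Theta'(z_0)=0$ for some $z_0\in(-1,1)$. There is $\psi\in C_c^\infty(\Omega)$ such that, for every $\varepsilon>0$, the datum $\Theta+\varepsilon\psi$ has no global solution with $\nabla u\in L^1_{\rm loc}([0,\infty);L^\infty)$ and $\sup_t\|\nabla\rho(t)\|_\infty<\infty$.*

**Limitations.** We do not treat zeros of infinite order, or intervals on which $\Theta$ is constant. We have not optimized $N$. For uniformly decreasing profiles, Theorem 1 does not imply the $H^m$ bounds and $L^2$ rates of [P, BMN].

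### Method

We use coordinates that follow the level sets of $\rho$. These isopycnal coordinates were used for the linear profile in [BCSW], and related level-set decompositions appear in [P, BJPW].

In these coordinates, the resolvent of the linearized operator is governed by a Schrödinger operator with potential $|k|^2(1+\tau\mu)$. We estimate it at a local length scale, in the spirit of Fefferman–Phong [F] and Shen [S], using Agmon-type weights. This gives decay in $C^{1,\delta}$-based norms without differentiating $\mu$ or dividing by it.

The nonlinearity loses one horizontal derivative. We recover it from a high-order energy estimate built on Alinhac's good unknown [A]. Coupling low-order decay with high-order energy bounds is a familiar scheme; see [GT]. Proposition 3 uses the "bubble" mechanism of Kiselev and Yao [KY].

In Sections 2–6, implicit constants depend only on $d,K,\alpha,\delta,N$.

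## 2. Isopycnal coordinates

**Normalization.** Let $\bar h(z)$ be the horizontal mean of $h_0$. Put
$$
z^*=z+\bar h(z),\qquad \Theta^*(z^*)=\Theta(z),\qquad h_0^*(x,z^*)=h_0(x,z)-\bar h(z).
$$
The map $z\mapsto z^*$ is a diffeomorphism of $[-1,1]$ that is $O(\varepsilon)$-close to the identity in $C^{1,\delta}$. Hence $\Theta^*$ satisfies (H) with a comparable constant, and $\|\Theta^*-\Theta\|_\infty+\|h_0^*\|_{\mathcal D}\lesssim\varepsilon$. Relation (1.2) holds for $(\Theta^*,h_0^*)$.

Since $h_0^*$ has zero horizontal mean, the set $\{\rho_0>\Theta^*(z)\}$ has measure $|\mathbb T^d|(z+1)$. So $\Theta^*$ is the decreasing rearrangement of $\rho_0$. From now on we assume that $h_0$ has zero horizontal mean and $\Theta^*=\Theta$.

**The equations.** We split vectors as $V=(V^{\rm h},V^{\rm v})\in\mathbb R^d\times\mathbb R$. Let $h\in C^1(\overline\Omega)$ vanish on $\partial\Omega$ and have small gradient. Then $X(x,z)=(x,z+h)$ is a diffeomorphism of $\overline\Omega$. Let $M=DX$, $J=1+\partial_zh$, and $\rho\circ X=\Theta(z)$. For a vector field $u$, put $v=u\circ X=(U,W)$ and
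$$
V=JM^{-1}v=v+(U\partial_zh,\,-U\cdot\nabla_xh),\qquad Z=M^Tv=v+W\nabla h. \tag{2.1}
$$
A change of variables and the chain rule give
$$
\int u\cdot\nabla p=\int V\cdot\nabla(p\circ X),\qquad M^T\big[(u+\rho\mathbf e)\circ X\big]=Z+\mu h\mathbf e+\nabla\Big(\Theta h+\int_0^z\Theta\Big).
$$
Therefore $u=-\mathbb P(\rho\mathbf e)$ if and only if
$$
V=\mathbb PV\qquad\text{and}\qquad Z+\mu h\mathbf e\ \text{ is a gradient}. \tag{2.2}
$$
Write $Z=J^{-1}M^TMV=V+B(\nabla h)V$, where the matrix $B$ is analytic near $0$ and $B(0)=0$. Then (2.2) is equivalent to
$$
V=-\mathbb P(\mu h\mathbf e)-\mathbb P(B(\nabla h)V). \tag{2.3}
$$
This equation has a unique solution $V=V(h)\in L^2$, which depends continuously on $h\in C^1$.

Now let $h$ be $C^1$ in time as well, and define $\zeta$ by $\zeta\circ X=z$. The chain rule gives $(\partial_t\zeta+u\cdot\nabla\zeta)\circ X=(V^{\rm v}-\partial_th)/J$. So $\rho=\Theta(\zeta)$ solves (1.1) provided that $\partial_th=V^{\rm v}(h)$. By (2.3), this equation reads
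$$
\partial_th+Lh=\mathcal N(h),\qquad Lh=\mathbf e\cdot\mathbb P(\mu h\mathbf e),\qquad\mathcal N(h)=-\mathbf e\cdot\mathbb P(B(\nabla h)V). \tag{2.4}
$$

## 3. Linear estimates

Write $f=\sum_{k\in\mathbb Z^d}f_k(z)e^{ik\cdot x}$. Let $[\,\cdot\,]_\gamma$ be the Hölder seminorm on $[-1,1]$, so that $[\,\cdot\,]_0$ is the oscillation. Throughout, $\gamma\in\{0,\delta\}$. For $s\ge0$ define
$$
|w|_{k,0}=\|w\|_\infty,\qquad|w|_{k,\delta}=\langle k\rangle^\delta\|w\|_\infty+[w]_\delta,\qquad\|f\|_{s,\gamma}=\sum_k\langle k\rangle^s|f_k|_{k,\gamma}.
$$
We write $\nabla_kw=(ikw,w')$.

**Lemma 4.** *Let $k\ne0$, and let $\tau=0$ or $|\arg\tau|\le3\pi/4$. For $F\in C^\gamma$ and $g\in L^\infty$, the problem*
$$
-w''+|k|^2(1+\tau\mu)w=-F'+g,\qquad w(\pm1)=0,
$$
*has a unique solution in $H^1_0$. Put $Q=[F]_\gamma+|k|^{\gamma-1}\|g\|_\infty$. There is a positive step function $\ell(z)$ such that, almost everywhere,*
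$$
|k|\ell\le1,\qquad|\tau|\mu\ell^2\lesssim1,\qquad|\tau|\ell^{2+\alpha}\lesssim1, \tag{3.1}
$$
$$
|w|+\ell|w'|\lesssim Q\ell^{1+\gamma}. \tag{3.2}
$$
*Moreover $|\nabla_kw|_{k,\gamma}\lesssim Q$.*

*Proof.* For $A_1,A_2\ge0$ we have
$$
|A_1+\tau A_2|\ge\cos(3\pi/8)\,(A_1+|\tau|A_2). \tag{3.3}
$$
Existence and uniqueness therefore follow from the Lax–Milgram theorem.

*Step 1: the local scale.* Let $a=|k|^2(1+|\tau|\mu)$ and $a(I)=\int_Ia$. By (H), $\|a\|_{L^\infty(I)}\le Ka(I)/|I|$. If $I\subset I'$ are intervals with $|I'\setminus I|\le|I'|/(2K)$, it follows that $a(I')\le2a(I)$. Iterating gives
$$
a(I')\lesssim(|I'|/|I|)^Ca(I)\qquad\text{for all intervals }I\subset I'. \tag{3.4}
$$

Let $I_1,\dots,I_n$, ordered from left to right, be the maximal dyadic subintervals of $[-1,1]$ with $|I|a(I)\le1$. They form a finite partition because $a$ is bounded. Each has a dyadic parent because $a\ge1$. Set $\ell=\ell_j:=|I_j|$ on $I_j$. Maximality and (3.4) give
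$$
1\lesssim\ell_ja(I_j)\le1,\qquad a\le K\ell_j^{-2}\ \text{ on }I_j. \tag{3.5}
$$
Together with (H), this proves (3.1).

Let $I_{ij}$ be the convex hull of $I_i\cup I_j$. It consists of $r=1+|i-j|$ cells. Applying (3.4) to the longest of them gives $|I_{ij}|a(I_{ij})\lesssim r^C$. Since $\ell_ia(I_{ij})\gtrsim1$, we obtain
$$
|I_{ij}|\lesssim(1+|i-j|)^C\ell_i. \tag{3.6}
$$

Put $E_j=\int_{I_j}(|w'|^2+a|w|^2)$. For $z,z'\in I_j$ we have $|w(z)|^2\le2|w(z')|^2+2\ell_jE_j$. Averaging in $z'$ against $a$ and using (3.5) yields
$$
\sup_{I_j}|w|^2\lesssim\ell_jE_j. \tag{3.7}
$$

*Step 2: a weighted estimate.* Fix $i$ and a point $z_i\in I_i$. For $\vartheta\in(0,1)$, let
$$
\chi(z)=\exp\Big(-\vartheta\Big|\int_{z_i}^z\frac{dz'}{\ell(z')}\Big|\Big).
$$
On $I_j$ we have $|\chi'|=\vartheta\chi/\ell_j$ and $\chi\asymp\chi_j:=e^{-\vartheta|i-j|}$, uniformly in $\vartheta$. Replace $F$ by $F-F(z_i)$ and test the equation with $\chi\bar w$. By (3.3) and (3.7),
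$$
\sum_j\chi_jE_j\lesssim\vartheta\sum_j\chi_jE_j+\sum_j\chi_j\Big(\|F-F(z_i)\|_{L^2(I_j)}+\ell_j^{3/2}\|g\|_\infty\Big)E_j^{1/2}.
$$
Fix $\vartheta$ small enough to absorb the first term. Since $\|g\|_\infty\le Q\ell_j^{\gamma-1}$, the bracket is at most $2Q|I_{ij}|^{1/2+\gamma}$. By Cauchy–Schwarz and (3.6),
$$
E_i\lesssim Q^2\ell_i^{1+2\gamma}\sum_je^{-\vartheta|i-j|}(1+|i-j|)^C\lesssim Q^2\ell_i^{1+2\gamma}. \tag{3.8}
$$

*Step 3: pointwise bounds.* By (3.7) and (3.8), $|w|\lesssim Q\ell_i^{1+\gamma}$ on $I_i$. The equation and (3.5) then give $|(w'-F)'|\lesssim Q\ell_i^{\gamma-1}$ on $I_i$. Hence
$$
|w'(z)-w'(z')|\lesssim Q|z-z'|^\gamma \tag{3.9}
$$
for $z,z'\in\overline{I_i}$. With (3.8), this gives $|w'|\lesssim Q\ell_i^\gamma$ on $I_i$, which proves (3.2).

Inequality (3.9) extends to adjacent cells through their common endpoint. If $z\in I_i$ and $z'\in I_j$ with $|i-j|\ge2$, then $|z-z'|\gtrsim\ell_i+\ell_j$, because neighbouring cells have comparable lengths by (3.6). In that case (3.9) follows from (3.2). Thus $[w']_\gamma\lesssim Q$.

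Finally, $|k||w|+|w'|\lesssim Q|k|^{-\gamma}$ by (3.1) and (3.2). Interpolation gives $|k|[w]_\gamma\lesssim Q$. ∎

**Lemma 5.** *For $s\ge0$ the following hold.*

1. *$\|\mathbb PF\|_{s,\gamma}\lesssim\|F\|_{s,\gamma}$.*
2. *If $V=\mathbb PV$, then $V^{\rm v}$ has zero horizontal mean and vanishes on $\partial\Omega$, and $\|\nabla V^{\rm v}\|_{s,\gamma}\lesssim\|V\|_{s+1,\gamma}$.*
3. *If $f$ has zero horizontal mean, then $\|\mathbb P(\mu f\mathbf e)\|_{s+1,\gamma}\lesssim\|\nabla Lf\|_{s,\gamma}\lesssim\|\nabla f\|_{s,\gamma}$.*

*Proof.* The zero mode of $\mathbb PF$ is $(F_0^{\rm h},0)$. For $k\ne0$,
$$
(\mathbb PF)_k=\Big(F_k^{\rm h}-\frac{k(k\cdot F_k^{\rm h})}{|k|^2}+\frac{ikw'}{|k|^2},\ w\Big),
$$
where $w(\pm1)=0$ and $-w''+|k|^2w=(ik\cdot F_k^{\rm h})'+|k|^2F_k^{\rm v}$. Lemma 4 with $\tau=0$ gives parts 1 and 3. For part 3, note that only the supremum of $F_k^{\rm v}=\mu f_k$ enters $Q$. Part 2 follows from these formulas and $\partial_zV^{\rm v}=-\operatorname{div}_xV^{\rm h}$. ∎

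In particular,
$$
(|k|^2-\partial_z^2)(Lf)_k=|k|^2\mu f_k. \tag{3.10}
$$

Let $\mathcal X$ be the Banach space of functions that vanish on $\partial\Omega$, have zero horizontal mean, and have finite norm $\|\nabla f\|_{1,\delta}$. By Lemma 5, $L$ is bounded on $\mathcal X$. We use seven seminorms $n_j\lesssim n_1$, with associated exponents $b_j$:

| $j$ | $n_j(f)$ | $b_j$ |
|---|---|---|
| 1 | $\Vert\nabla f\Vert_{1,\delta}$ | $0$ |
| 2 | $\Vert\nabla f\Vert_{1,0}$ | $\beta$ |
| 3 | $\Vert f\Vert_{1,0}$ | $(1+\delta)/(2+\alpha)$ |
| 4 | $\Vert\mu^{1/2}f\Vert_{1,0}$ | $1/2+\beta$ |
| 5 | $\Vert\mu f\Vert_{1,0}$ | $(1+\delta)/2$ |
| 6 | $\Vert\nabla Lf\Vert_{1,\delta}$ | $1$ |
| 7 | $\Vert\nabla Lf\Vert_{1,0}$ | $1+\beta$ |

Note that $b_j\le1$ for $j\le6$.

**Lemma 6.** *For $f\in\mathcal X$, $t\ge0$ and $1\le j\le7$,*
$$
n_j(e^{-tL}f)\lesssim\langle t\rangle^{-b_j}n_1(f),\qquad n_7(e^{-tL}f)\lesssim\langle t\rangle^{-1}n_2(f).
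$$

*Proof.* For $t\le1$, use the boundedness of $L$ in the norms $n_1$ and $n_2$.

By (3.10), the equation $(1+\tau L)w=f$ is, mode by mode, the problem of Lemma 4 with $F=f_k'$ and $g=|k|^2f_k$. For these data, $Q\lesssim|\nabla_kf_k|_{k,\gamma}$. By (3.1) and the boundedness of $\mu$,
$$
\ell^\delta\lesssim|\tau|^{-b_2},\qquad\ell^{1+\delta}\lesssim|\tau|^{-b_3},\qquad\mu^{1/2}\ell^{1+\delta}\lesssim|\tau|^{-b_4},\qquad\mu\ell^{1+\delta}\lesssim(\mu\ell^2)^{\frac{1+\delta}2}\lesssim|\tau|^{-b_5}.
$$
So for $|\arg\tau|\le3\pi/4$ the operator $1+\tau L$ is invertible on $\mathcal X$, and
$$
n_j((1+\tau L)^{-1}f)\lesssim|\tau|^{-b_j}n_1(f)\quad(j\le5),\qquad n_2((1+\tau L)^{-1}f)\lesssim n_2(f).
$$
The last bound is the case $\gamma=0$ of Lemma 4.

For $t\ge1$, let $\Gamma_t$ be the boundary of $\{|\lambda|>1/t,\ |\arg\lambda|<3\pi/4\}$, oriented upwards. For $r=0,1$,
$$
L^re^{-tL}=\frac1{2\pi i}\int_{\Gamma_t}(-\lambda)^re^{\lambda t}(1+\lambda^{-1}L)^{-1}\frac{d\lambda}\lambda .
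$$
All the claims follow, since $\int_{\Gamma_t}|e^{\lambda t}||\lambda|^{b-1}|d\lambda|=C_bt^{-b}$. ∎

## 4. The nonlinearity and a regularized problem

For $\theta\in(0,1]$, put $\|f\|_s^\theta=\|f\|_{s,0}+\theta\|f\|_{s,\delta}$. These are algebra norms, uniformly in $\theta$, because
$$
|fg|_{k+l,\delta}\le|f|_{k,\delta}\|g\|_\infty+\|f\|_\infty|g|_{l,\delta},\qquad\langle k+l\rangle\le\langle k\rangle\langle l\rangle.
$$
We expand $B$ in a power series and solve (2.3) by a Neumann series, using Lemma 5. Recalling that $v=MV/J$, we obtain a constant $c_*>0$, independent of $\theta$, such that
$$
\|\nabla h\|_1^\theta\le c_*\ \Longrightarrow\ \|V\|_1^\theta+\|v\|_1^\theta\lesssim\|\nabla Lh\|_1^\theta, \tag{4.1}
$$
$$
\|\nabla h\|_2^\theta\le c_*\ \Longrightarrow\ \|\nabla\mathcal N(h)\|_1^\theta\lesssim\|\nabla h\|_2^\theta\|V\|_2^\theta\lesssim\|\nabla h\|_2^\theta\|\nabla Lh\|_1^\theta. \tag{4.2}
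$$
The same series shows that, for some $c_0>0$, the map $h\mapsto V^{\rm v}(h)$ is Lipschitz from the ball $\{n_1\le2c_0\}$ of $\mathcal X$ to the norm $\|\nabla\cdot\|_{0,\delta}$.

For $\nu\in(0,1)$, consider
$$
\partial_th=\nu\Delta_xh+V^{\rm v}(h),\qquad h(0)=\sum_{|k|\le1/\nu}(h_0)_ke^{ik\cdot x}. \tag{4.3}
$$
We have $\|h(0)\|_{\mathcal D}\lesssim\varepsilon$, and $n_1(h(0))\lesssim\varepsilon\sum_k\langle k\rangle^{4-N}\lesssim\varepsilon$.

The heat semigroup satisfies $\|e^{\nu t\Delta_x}f\|_{1,\delta}\lesssim(1+(\nu t)^{-1/2})\|f\|_{0,\delta}$. The contraction principle therefore solves the equation in $C([0,T_\nu];\mathcal X)$ for any datum with $n_1\le c_0$. The time $T_\nu>0$ is independent of the datum.

This argument holds with the same constants if we insert the weight $e^{\sigma|k|}$, $\sigma>0$, in all norms. Indeed, the weight is submultiplicative and the linear estimates hold mode by mode. If a datum has $n_1<c_0$ and one of its weighted norms is finite, then its weighted norm is at most $c_0$ for small $\sigma$, by dominated convergence. Thus the solution of (4.3) continues, and stays analytic in $x$, as long as $n_1(h)<c_0$. This justifies all the horizontal differentiations below.

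For a solution on $[0,T]$, set
$$
D=D(T)=\sup_{0\le t\le T}\sum_{j=1}^7\langle t\rangle^{b_j}n_j(h(t)).
$$
This quantity is continuous in $T$, and $D(0)\lesssim\varepsilon$. All estimates below are uniform in $\nu$ and $T$.

## 5. High horizontal derivatives

**Proposition 7.** *If $D$ is sufficiently small, then for $t\le T$ and $k\ne0$,*
$$
|(\nabla h)_k|_{k,0}\lesssim\varepsilon\langle t\rangle|k|^{2-N},\qquad|(\nabla h)_k|_{k,\delta}\lesssim\varepsilon\langle t\rangle^{3/2}|k|^{3-N}. \tag{5.1}
$$

*Proof.* Put $\omega=\langle t\rangle^{-1-\beta}$, which is integrable in time. The definition of $D$, and (4.1) with $\theta=\langle t\rangle^{-\beta}$, give
$$
\|\nabla h\|_{1,\delta}\le D,\qquad\|v\|_{1,0}\lesssim D\omega,\qquad\|v\|_{1,\delta}\lesssim D\langle t\rangle^{-1},\qquad\|\mu|\nabla_xh|^2\|_\infty\lesssim\omega. \tag{5.2}
$$

At fixed $z$, let $\|f\|_{(n)}^2$ be the sum of $\|\partial f\|_{L^2(\mathbb T^d)}^2$ over all horizontal derivatives $\partial$ of order $n$. For $n\ge2$ we use Poincaré's inequality $\|f\|_{(n)}\lesssim\|f\|_{(n+1)}$ and the standard Moser inequalities on $\mathbb T^d$:
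$$
\|fg\|_{(n)}\lesssim\|f\|_\infty\|g\|_{(n)}+\|g\|_\infty\|f\|_{(n)},\qquad\|\Phi(f)\|_{(n)}\lesssim\|f\|_{(n)},
$$
$$
\|\partial(fg)-f\partial g\|_{L^2}\lesssim\|\nabla_xf\|_\infty\|g\|_{(n-1)}+\|g\|_\infty\|f\|_{(n)}.
$$
In the composition estimate, $\Phi$ is smooth and $\|f\|_\infty\lesssim1$.

*Step 1: two identities.* By (2.2),
$$
\partial_zZ^{\rm h}=\nabla_x(Z^{\rm v}+\mu h),\qquad\partial_zV^{\rm v}=-\operatorname{div}_xV^{\rm h}.
$$
Hence $Z^{\rm h}=U+W\nabla_xh$ and $V^{\rm v}=W-U\cdot\nabla_xh$ are Lipschitz in $z$, together with their horizontal derivatives. The same is then true of $v$. Expanding the two equations gives
$$
\partial_zU+(\partial_zW)\nabla_xh=J\nabla_xW+\mu\nabla_xh,\qquad\partial_zW-\partial_zU\cdot\nabla_xh=-J\operatorname{div}_xU.
$$
Solving this linear system, we get
$$
\partial_zv=\mu\,\Phi_1(\nabla_xh)+\Phi_2(\nabla h)\nabla_xv, \tag{5.3}
$$
with $\Phi_1,\Phi_2$ smooth and $\Phi_1(0)=0$. Consequently, for $2\le n\le N-1$,
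$$
\|\partial_zv\|_{(n)}\lesssim\mu\|h\|_{(n+1)}+\omega\|\nabla h\|_{(n)}+\|v\|_{(n+1)}. \tag{5.4}
$$

Next let $g=\nabla h$. Differentiating (4.3) and using $\partial_zV^{\rm v}=-\operatorname{div}_x(JU)$ gives
$$
(\partial_t+U\cdot\nabla_x-\nu\Delta_x)g=\Big(\nabla_xW-\sum_j\partial_{x_j}h\,\nabla_xU_j,\ -J\operatorname{div}_xU\Big)=:\Phi_3(g)\nabla_xv, \tag{5.5}
$$
where $\Phi_3$ is affine. At each $z$, the usual transport energy estimate and (5.2) give
$$
\frac d{dt}\|g\|_{(n)}\lesssim\omega\|g\|_{(n)}+\|v\|_{(n+1)},\qquad2\le n\le N-1. \tag{5.6}
$$

*Step 2: the energy estimate.* Define
$$
E=\int_{-1}^1\mu\|h\|_{(N)}^2\,dz,\qquad Y^2=\int_{-1}^1\|\nabla h\|_{(N-1)}^2\,dz,\qquad G^2=\int_{-1}^1\|v\|_{(N)}^2\,dz.
$$
Let $\partial$ be a horizontal derivative of order $N$ and put $H=\partial h$, so that $\|H\|_{L^2(\Omega)}\lesssim Y$. Introduce the good unknowns
$$
\widetilde V=\partial V-\big(\partial_z(HU),\,-\operatorname{div}_x(HU)\big),\qquad\widetilde Z=\partial Z-\nabla(HW).
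$$
Since $H=0$ on $\partial\Omega$, (2.2) shows that $\widetilde V$ is orthogonal to gradients and that $\widetilde Z+\mu H\mathbf e$ is a gradient. Hence
$$
\int\mu H\widetilde V^{\rm v}=-\int\widetilde V\cdot\widetilde Z.
$$
Also $\partial_tH=\nu\Delta_xH+\widetilde V^{\rm v}-\operatorname{div}_x(HU)$. As $\mu\ge0$ does not depend on $x$,
$$
\frac12\frac d{dt}\int\mu H^2\le-\int\widetilde V\cdot\widetilde Z-\frac12\int\mu H^2\operatorname{div}_xU. \tag{5.7}
$$

When we substitute (2.1) into the good unknowns, the terms containing $\nabla H$ cancel:
$$
\widetilde V=\partial v+H(-\partial_zU,\operatorname{div}_xU)+r_1,\qquad\widetilde Z=\partial v-H\nabla W+r_2.
$$
The components of $r_1,r_2$ are signed sums of commutators $\partial(v_ig_j)-v_i\partial g_j$. Their $L^2(\Omega)$ norms are therefore $\lesssim\omega Y+DG$. By (5.3), $|\nabla v|\lesssim\omega+\mu|\nabla_xh|$. Using the last bound in (5.2), we get
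$$
\|\widetilde V-\partial v\|_{L^2}+\|\widetilde Z-\partial v\|_{L^2}\lesssim\omega Y+(\omega E)^{1/2}+DG.
$$
Summing (5.7) over $\partial$, we obtain for small $D$
$$
E'+G^2\lesssim\omega E+\omega^2Y^2\le\omega\big(E+Y^2/\langle t\rangle\big). \tag{5.8}
$$

By (5.6) with $n=N-1$, we have $(Y^2)'\lesssim\omega Y^2+GY$. Therefore
$$
\Big(\frac{Y^2}{\langle t\rangle}\Big)'\le C\omega\frac{Y^2}{\langle t\rangle}+CG\frac Y{\langle t\rangle}-\frac{Y^2}{\langle t\rangle^2}\le C\omega\frac{Y^2}{\langle t\rangle}+C^2G^2.
$$
Add a small multiple of this inequality to (5.8). Grönwall's lemma gives
$$
E(t)+\frac{Y(t)^2}{\langle t\rangle}+\int_0^tG^2\lesssim\varepsilon^2. \tag{5.9}
$$
In particular, $\int_0^tG\lesssim\varepsilon\langle t\rangle^{1/2}$.

*Step 3: bounds uniform in $z$.* Take the $L^2_z$ norm of (5.4) with $n=N-1$. The result is $\lesssim E^{1/2}+\omega Y+G\lesssim\varepsilon+G$. The Sobolev embedding in $z$ then gives
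$$
\sup_z\|v\|_{(N-1)}\lesssim\varepsilon+G. \tag{5.10}
$$
Now (5.6) with $n=N-2$ yields
$$
\sup_z\|g\|_{(N-2)}\lesssim\varepsilon\langle t\rangle. \tag{5.11}
$$
Since $h$ vanishes at $z=-1$, we also have $\sup_z\|h\|_{(N-1)}\lesssim Y$. So (5.4) with $n=N-2$ gives
$$
\operatorname*{ess\,sup}_z\|\partial_zv\|_{(N-2)}\lesssim\varepsilon\langle t\rangle^{1/2}+G. \tag{5.12}
$$

*Step 4: the Hölder bound.* Fix $z\ne z'$ and write $\hat f=(f(z)-f(z'))/|z-z'|^\delta$. Let $\Phi_3^0$ be the linear part of $\Phi_3$. By (5.5),
$$
(\partial_t+U(z)\cdot\nabla_x-\nu\Delta_x)\hat g=-\hat U\cdot\nabla_xg(z')+\Phi_3(g(z'))\nabla_x\hat v+\Phi_3^0(\hat g)\nabla_xv(z).
$$
By (5.2), $g$ and $\hat g$ are bounded in $W^{1,\infty}_x$, and $\|\hat v\|_{W_x^{1,\infty}}\lesssim\langle t\rangle^{-1}$. The transport estimate and the Moser inequalities give
$$
\frac d{dt}\|\hat g\|_{(N-3)}\lesssim\omega\|\hat g\|_{(N-3)}+\|v(z)\|_{(N-2)}+\|\hat v\|_{(N-2)}+\langle t\rangle^{-1}\|g(z')\|_{(N-2)}.
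$$
By (5.10)–(5.12), the last three terms are $\lesssim\varepsilon\langle t\rangle^{1/2}+G$. Thus $\|\hat g\|_{(N-3)}\lesssim\varepsilon\langle t\rangle^{3/2}$, uniformly in $z,z'$. Taking Fourier coefficients here and in (5.11) proves (5.1). ∎

## 6. Proof of Theorem 1

**Closing the estimates.** Suppose that $D=D(T)\le c_1$, where $c_1<c_0$ is a small constant. Put
$$
\eta=\frac3{2(N-d-4)},\qquad\kappa=\beta-\eta,\qquad\theta=\langle t\rangle^{-\beta},\qquad R=\langle t\rangle^\eta.
$$
Our choice of $N$ gives $\kappa>0$. We use the definition of $D$ for $|k|\le R$, and (5.1) for $|k|>R$:
$$
\|\nabla h\|_2^\theta\lesssim DR\theta+\varepsilon\langle t\rangle R^{d+4-N}+\varepsilon\theta\langle t\rangle^{3/2}R^{d+5-N}\lesssim(D+\varepsilon)\langle t\rangle^{-\kappa}.
$$
Here we used $R^{N-d-4}=\langle t\rangle^{3/2}$ and $\kappa\le1/2$.

For small $c_1$ and $\varepsilon_0$, the estimate (4.2) therefore applies. Since $\|\nabla Lh\|_1^\theta\le D\theta\langle t\rangle^{-1}$, it gives
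$$
n_1(\mathcal N)+\langle t\rangle^\beta n_2(\mathcal N)\lesssim(D+\varepsilon)D\,\langle t\rangle^{-1-\kappa}. \tag{6.1}
$$

The semigroup $S(t)=e^{\nu t\Delta_x}e^{-tL}$ obeys the bounds of Lemma 6, and
$$
h(t)=S(t)h(0)+\int_0^tS(t-s)\mathcal N(h(s))\,ds.
$$
For $j\le6$ we have $b_j\le1$, so
$$
\int_0^t\langle t-s\rangle^{-b_j}\langle s\rangle^{-1-\kappa}\,ds\lesssim\langle t\rangle^{-b_j}.
$$
For $j=7$ we use the first bound of Lemma 6 when $s<t/2$, and the second when $s>t/2$. The resulting integrals satisfy
$$
\int_0^{t/2}\langle t-s\rangle^{-1-\beta}\langle s\rangle^{-1-\kappa}\,ds+\int_{t/2}^t\langle t-s\rangle^{-1}\langle s\rangle^{-1-\beta-\kappa}\,ds\lesssim\langle t\rangle^{-1-\beta}.
$$
Altogether, $D\lesssim\varepsilon+(D+\varepsilon)D$. Choosing first $c_1$ and then $\varepsilon_0$ small gives $D\le C\varepsilon\le c_1/2$. By continuity and Section 4, the solution $h^\nu$ of (4.3) is global, and $D(\infty)\le C\varepsilon$.

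**The limit $\nu\to0$.** The functions $h^\nu$ are uniformly bounded in $C^{1,\delta}(\overline\Omega)$, and $\partial_th^\nu$ is uniformly bounded in $L^\infty$. So a subsequence converges to some $h$ in $C([0,T];C^1(\overline\Omega))$ for every $T$, and $h(0)=h_0$.

Then $V(h^\nu)\to V(h)$ in $C([0,T];L^2)$. The convergence is also uniform, by the Hölder bound (4.1). Moreover $\nu\Delta_xh^\nu\to0$ uniformly. Hence $h$ is a $C^1$ solution of (2.4), and Section 2 gives a solution $\rho=\Theta(\zeta)$ of (1.1).

The bounds $D\le C\varepsilon$, (5.2) and (6.1) pass to the limit by lower semicontinuity. This gives (1.4) and the velocity bound in (1.3). The uniform Lipschitz bound for $v$, which follows from (5.2) and (5.3), also passes to the limit. So $\rho$ and $u$ are uniformly Lipschitz in space. Since $\zeta(t)\to y$ in $C^1$, we have $\rho(t)\to\Theta$ in $C^1$ whenever $\Theta\in C^1$.

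For $z'$ between $z$ and $z+h(x,z)$, the bound $|\partial_zh|\le1/2$ gives $|h(x,z')|\ge|h(x,z)|/2$. Therefore
$$
|(\rho-\Theta)(x,z+h)|=\Big|\int_z^{z+h}\mu\Big|\le2\|\mu h\|_\infty\lesssim\varepsilon\langle t\rangle^{-\frac{1+\delta}2}. \tag{6.2}
$$
This completes the proof of (1.3).

**Uniqueness and regularity.** The difference $w=\rho_1-\rho_2$ of two Lipschitz solutions satisfies $\partial_tw+u_1\cdot\nabla w=\mathbb P(w\mathbf e)\cdot\nabla\rho_2$. Thus $\frac d{dt}\|w\|_{L^2}^2\le2\|\nabla\rho_2\|_\infty\|w\|_{L^2}^2$, which gives uniqueness.

Finally, let $\rho_0\in H^m$ with $m>(d+3)/2$. The projection $\mathbb P$ is bounded on $H^m(\Omega)$, and $u$ is tangent to $\partial\Omega$. The classical energy method therefore gives a local $H^m$ solution with
$$
\frac d{dt}\|\rho\|_{H^m}\le C_m(\|\nabla u\|_\infty+\|\nabla\rho\|_\infty)\|\rho\|_{H^m}.
$$
By uniqueness it coincides with our solution, so it continues for all time. ∎

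## 7. Sharpness

**Proof of Theorem 2.** Constants may now depend on $\Theta$, $\varphi$ and $m$. Since $h_0$ has zero horizontal mean, $\Theta^*=\Theta$. The upper bounds follow from Theorem 1 with $\delta=1$.

Put $\ell=t^{-1/(2+\alpha)}$, and let $f(t,z)$ be the real part of the Fourier coefficient of $h$ at $k=(1,0,\dots,0)$. Then $f(0)=\varepsilon\varphi/2$ and $\|f(t)\|_\infty\lesssim\varepsilon\ell^2$. Since $\alpha>0$,
$$
\int_0^t\|f(s)\|_\infty\,ds\lesssim\varepsilon t\ell^2=\varepsilon\ell^{-\alpha}.
$$
Apply $1-\partial_z^2$ to this mode of (2.4) and integrate in time. By (3.10) and (6.1),
$$
f''(t)=f''(0)+f(t)-f(0)+\mu\int_0^tf(s)\,ds+O_{L^\infty}(\varepsilon^2).
$$
For $c\in(0,1)$, $|z-z_0|\le c\ell$ and large $t$, it follows that
$$
f''(t,z)\ge\varepsilon(1-C\ell^2-Cc^\alpha-C\varepsilon).
$$
Fix $c$ small. For small $\varepsilon$ and large $t$, we then have $f''\ge\varepsilon/2$ on $I=[z_0+c\ell/2,\,z_0+c\ell]$. Hence $\sup_I|f|\gtrsim\varepsilon\ell^2$ and $\sup_I|f'|\gtrsim\varepsilon\ell$. This proves the lower bounds for $h$ and $\nabla h$.

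Since $\partial_t\partial_zh=-\operatorname{div}_x(JU)$ and $\partial_zh\to0$, we have
$$
\varepsilon\ell\lesssim\|f'(t)\|_\infty\lesssim\int_t^\infty\|u(s)\|_\infty\,ds.
$$
This proves the claim about $u$.

Choose $(x_*,z_*)$ with $z_*\in I$ and $|h(t,x_*,z_*)|\gtrsim\varepsilon\ell^2$. Let $q(y)=\rho(t,x_*,y)-\Theta(y)$. Since $\|h\|_\infty\lesssim\varepsilon\ell^2\ll\ell$, the identity in (6.2) gives
$$
|q(z_*+h(t,x_*,z_*))|\gtrsim\varepsilon\ell^{2+\alpha}=\varepsilon/t,\qquad|q(z_0+h(t,x_*,z_0))|\lesssim(\varepsilon\ell^2)^{1+\alpha}=o(\varepsilon/t).
$$
The first inequality is the lower bound for the density. The two points are at distance $O(\ell)$, so $\|q'\|_\infty\gtrsim\varepsilon\ell^{1+\alpha}$. On the other hand, $\|q\|_\infty\lesssim\varepsilon\ell^{2+\alpha}$. The interpolation inequality $\|q'\|_\infty^m\lesssim\|q\|_\infty^{m-1}\|q\|_{C^m}$ now gives
$$
\|q\|_{C^m}\gtrsim\varepsilon\ell^{2+\alpha-m}=\varepsilon\,t^{\frac m{2+\alpha}-1},
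$$
where the norm is infinite if $q\notin C^m$. ∎

**Proof of Proposition 3.** Let $\psi=\psi_1(x)\psi_2(y)$. Here $\psi_1$ is smooth, is supported in the open unit ball $\mathcal B\subset\mathbb T^d$, and has $\psi_1(0)=1$. The function $\psi_2\in C_c^\infty(-1,1)$ equals $y-z_0$ near $z_0$.

Put $\rho_0=\Theta+\varepsilon\psi$ and $a=\Theta(z_0)$. Then $\rho_0\le a$ on the boundary of $\mathcal B\times(z_0,1)$. Since $\Theta'(z_0)=0$, we have $b:=\rho_0(0,y_1)>a$ for some $y_1$ slightly above $z_0$. So the component $O$ of $\{\rho_0>a\}$ containing $(0,y_1)$ lies in $\mathcal B\times(z_0,1)$. In particular, every loop in $O$ is contractible in $\overline\Omega$.

Suppose that a solution with the stated bounds exists. Its flow maps $\Psi_t$ are homeomorphisms of $\overline\Omega$. Hence $\Psi_t(O)$ is a component of $\{\rho(t)>a\}$ whose loops are all contractible in $\overline\Omega$. It contains the point $P_t=\Psi_t(0,y_1)$, where $\rho(t)=b$.

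The identity $\frac d{dt}\int y\rho=-\|u\|_{L^2}^2$ gives times $t_n\to\infty$ with $u(t_n)\to0$ in $L^2$. By the Arzelà–Ascoli theorem, a subsequence of $\rho(t_n)$ converges uniformly to some $\rho_\infty$. Then $\mathbb P(\rho_\infty\mathbf e)=0$, so $\rho_\infty$ depends only on $y$.

For large $n$ along this subsequence, it follows that $\rho(t_n)>a$ on the whole horizontal torus through $P_{t_n}$. This torus lies in $\Psi_{t_n}(O)$ and contains a noncontractible loop, a contradiction. ∎
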